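\documentclass[a4paper,11pt]{article}

\usepackage{amsthm,amsmath,amsfonts,amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}
\def\PP{\mathbb{P}}
\def\one{\mathbf{1}}
\def\A{\mathcal{A}}
\def\G{\mathcal{G}}
\def\eps{\varepsilon}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\cyc}{\mathrm{cyc}}
\newcommand{\bydef}{\stackrel{\rm def}{=}}

\begin{document}

\title{First-Order Transitions of High-Dimensional Random-Cluster Models
with Real Cluster Weight}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The random-cluster model on $\Z^d$ is expected to have a first-order
transition for every cluster weight $q>2$ when $d$ is large. Biskup and
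Chayes proved this for integer $q$. Their argument needs reflection
positivity, which fails for the other values of $q$. We prove that for every
real $q>2$ and every large enough $d$, the free and wired measures differ at
some parameter, where the edge density and the percolation probability both
jump. We further show that this parameter and the percolation threshold are
both asymptotic to $\frac{q-1}{q-2}\cdot\frac{\log(q-1)}{d}$. The proof
couples several configurations and follows their envelopes. This turns a
mean-field estimate at one scale into an estimate at all scales.
\end{abstract}

\smallskip
{\noindent\bf AMS classification (2020):} Primary: 60K35, 82B26.
Secondary: 82B20, 60E15.

\section{Introduction}

The random-cluster model is a percolation model in which each connected
component receives a weight $q\ge1$. It contains Bernoulli percolation
($q=1$), the Ising model ($q=2$) and the Potts models ($q=3,4,\dots$). One of
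its main open problems is to determine the order of the phase transition on
$\Z^d$. It is conjectured that the transition is continuous below some value
$Q(d)$ of $q$ and of first order above it, with $Q(d)=2$ for $d\ge6$
\cite[Section 6.4]{Gr}.

The planar case is settled, with $Q(2)=4$ \cite{DST,DGHMT}. On the complete
graph, Bollob\'as, Grimmett and Janson \cite{BGJ} showed that the transition
is of first order exactly when $q>2$. Bencs, Borb\'enyi and Csikv\'ari
\cite{BBC} obtained a first-order transition for all real $q>2$ on regular
graphs of large girth. On $\Z^d$ with $d\ge3$ there are two known
approaches, and each has a limitation.
\begin{itemize}
\item
Contour arguments give a first-order transition when $q$ is large. This is due
to Koteck\'y and Shlosman \cite{KS} for Potts models and to Laanait et al.\
\cite{LMMRS} for real $q$. The required value of $q$ grows with $d$, so these
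results do not cover a fixed $q$ in high dimension.

\item
Comparison with mean-field theory applies to a fixed $q$ and large $d$. For
Potts models, Kesten and Schonmann \cite{KeS} found the asymptotics of the
critical point, and Biskup and Chayes \cite{BC} proved that the energy and the
magnetization jump for every integer $q\ge3$. The proof of the jump rests on
the infrared bound, hence on reflection positivity. The random-cluster measure
is not reflection positive when $q$ is not an integer \cite{Bi}.
\end{itemize}
To our knowledge, no dimension was known in which the model with, say, $q=5/2$
or $q=7/2$ has a first-order transition.

In this paper we prove that there is such a transition for every real $q>2$ in
all large enough dimensions (Theorem~\ref{thm:main}). Near the transition,
mean-field theory shows that most small regions look either ordered or
disordered. The difficulty is to exclude a mixture of the two kinds of regions
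on a much larger scale, which would smooth out the jump.

We do this with envelopes. To sample non-monotone Markov chains by coupling
from the past \cite{PW}, Bu\v{s}i\'c, Gaujal and Pin \cite{BGP} drive all
trajectories with the same random events and follow their supremum and infimum
in a lattice. Similarly, we take the supremum and infimum of $K$ coupled configurations generated edge
by edge, and we keep the intermediate order statistics too. If the
configurations are close to equilibrium, so are their envelopes
(Section~\ref{sec:env}). If the configurations mix the two phases, then one
envelope mixes them on a shorter scale (Section~\ref{sec:two}). Repeating the
operation brings a mixture down to a scale where it is already known to be
impossible. This yields a criterion for a first-order transition that needs
neither reflection positivity nor a contour expansion
(Section~\ref{sec:scale}).

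The last part (Section~\ref{sec:appl}) checks the criterion in high dimension
and locates the percolation threshold. The mean-field estimate, which uses the
two-spin approximation of \cite{BBC}, is proved in the appendix.

\section{Definitions and Basic Properties}

Throughout, $q>2$ is a fixed real number. We write $T=(\Z/L\Z)^d$ for the
torus, $N=L^d$ for its size and $E$ for its set of $dN$ edges. The group
generated by translations, permutations of coordinates and sign changes, on
$T$ or on $\Z^d$, is denoted by $\Gamma$. A configuration is an element
$\omega\in\{0,1\}^E$, and an edge $e$ is open if $\omega_e=1$. The operations
$\vee$ and $\wedge$ are the componentwise maximum and minimum.

\subsection{Random-Cluster Measures}

For $0<p<1$, put $v=p/(1-p)$ and $\lambda=2dv$. The random-cluster measure on
$T$ is
$$\mu(\omega)=Z^{-1}v^{|\omega|}q^{\kappa(\omega)},$$
where $|\omega|$ counts the open edges and $\kappa(\omega)$ the clusters. Let
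$\phi^0$ and $\phi^1$ be the free and wired measures on $\Z^d$. Let $\theta^i$
be the $\phi^i$-probability that the origin lies in an infinite cluster, and
let $\Delta^i\bydef2d\,\phi^i(\omega_e=1)$ be the mean open degree. The
threshold $p_c=\sup\{p:\theta^i(p)=0\}$ does not depend on $i$.

We use the following standard facts \cite[Chapters 3--5]{Gr}.
\begin{itemize}
\item[$(F_1)$] $\mu(\omega\vee\omega')\mu(\omega\wedge\omega')\ge
\mu(\omega)\mu(\omega')$. Any $j$ given edges are all open with probability at
most $p^j$.
\item[$(F_2)$] Let an event $\A$ depend only on the edges inside a box $B$,
whose set of boundary vertices is $\partial B$. For any two states $\xi,\xi'$
of the other edges, $\mu(\A\mid\xi)\le q^{2|\partial B|}\mu(\A\mid\xi')$.
\item[$(F_3)$] The measures $\phi^0,\phi^1$ are $\Gamma$-invariant, ergodic
under translations and positively associated. They satisfy the DLR equations
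and have at most one infinite cluster. They increase stochastically with $p$,
and $\phi^1$ dominates $\phi^0$.
\item[$(F_4)$] The free energy $f=\lim_{L\to\infty}N^{-1}\log Z$ is convex in
$\log v$, with left and right derivatives $\Delta^0/2$ and $\Delta^1/2$. It is
differentiable exactly where $\phi^0=\phi^1$.
\end{itemize}
We call $p$ (or $\lambda$) {\em regular} if $\phi^0=\phi^1$, and we then drop
the superscripts. All but countably many values are regular. At a regular
value, comparison of boundary conditions shows that $\mu$ converges locally to
$\phi$ as $L\to\infty$.

\subsection{The Transition}

The constants of the model on the complete graph are
$$\lambda_c=\frac{2(q-1)}{q-2}\log(q-1),\qquad \theta_*=\frac{q-2}{q-1},$$
$$a_0=\frac{\lambda_c}{q},\qquad
a_1=\frac{\lambda_c}{q}\left(1+(q-1)\theta_*^2\right).$$

\begin{theorem}\label{thm:main}
For every real $q>2$ there is $d_0(q)$ with the following property. For each
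$d\ge d_0(q)$ there is a parameter $p_t=p_t(q,d)$ at which $\phi^0\ne\phi^1$
and the free energy is not differentiable. Moreover, as $d\to\infty$:
\begin{itemize}
\item[(i)] $2dp_t\to\lambda_c$, $\Delta^0(p_t)\to a_0$ and
$\Delta^1(p_t)\to a_1$;
\item[(ii)] $\theta^0(p_t)\to0$ and $\liminf\theta^1(p_t)\ge\theta_*^2$;
\item[(iii)] $p_c\le p_t$ and $2dp_c\to\lambda_c$.
\end{itemize}
\end{theorem}

The proof is completed in Section~\ref{sec:appl}.

\begin{remark}\label{rem:pc}
We prove that $p_t/p_c\to1$, but not that $p_t=p_c$. As in the theorem of
\cite{BC} for integer $q$, the order parameter just below the jump is shown to
be small, and is not shown to vanish. Equality would follow from the conjecture
that every $p\ne p_c$ is regular.
\end{remark}

\subsection{Cheap Laws}

We write $H$ for Shannon entropy, $h(m)=-m\log m-(1-m)\log(1-m)$, and $\KL$
for relative entropy. We will often use the entropy inequality
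\begin{equation}\label{eq:ent}
\E_\nu X\le\KL(\nu\|\nu')+\log\E_{\nu'}e^X ,
\end{equation}
valid for any laws $\nu,\nu'$ and any function $X$ on a finite set.

\begin{definition}
A law $\nu$ on $\{0,1\}^E$ is {\em $D$-cheap} if it is $\Gamma$-invariant and
$\KL(\nu\|\mu)\le DN$.
\end{definition}

The measure $\mu$ is $D$-cheap for all $D\ge0$. Our estimates will hold for
all cheap laws at once, because taking envelopes leads from one cheap law to
another.

\section{Envelopes}\label{sec:env}

\subsection{Envelopes of a Grand Coupling}

\begin{definition}
The {\em envelopes} of $K$ configurations $\omega^1,\dots,\omega^K$ are the
configurations $\omega^{(1)}\ge\dots\ge\omega^{(K)}$ given by
$$\omega^{(k)}_e=\one\{\omega^1_e+\dots+\omega^K_e\ge k\}.$$
\end{definition}

Thus $[\omega^{(K)},\omega^{(1)}]$ is the smallest lattice interval containing
all the $\omega^j$, which is the envelope of \cite{BGP}.

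Let $\nu_1,\dots,\nu_K$ be laws on $\{0,1\}^E$. Fix an order on $E$ and take
independent uniform variables $U_e$ on $[0,1]$. Going through the edges in
order, set $\omega^j_e=\one\{U_e\le p^j_e\}$, where $p^j_e$ is the
$\nu_j$-probability that $e$ is open given the values already assigned to
$\omega^j$. Then $\omega^j$ has law $\nu_j$. We call this the {\em grand
coupling} of the $\nu_j$.

\begin{lemma}\label{lem:sort}
In the grand coupling,
$$\sum_kH(\omega^{(k)})\ge\sum_jH(\omega^j)
\qquad\text{and}\qquad
\prod_k\mu(\omega^{(k)})\ge\prod_j\mu(\omega^j).$$
\end{lemma}

\begin{proof}
Let $p^{[k]}_e$ be the $k$-th largest of $p^1_e,\dots,p^K_e$. Then
$\omega^{(k)}_e=\one\{U_e\le p^{[k]}_e\}$. Apply the chain rule to
$\omega^{(k)}$ and condition each term on the earlier edges of all $K$
configurations. Conditioning decreases entropy, so
$H(\omega^{(k)})\ge\sum_e\E h(p^{[k]}_e)$. The sum of the right-hand sides over
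$k$ is $\sum_j\sum_e\E h(p^j_e)=\sum_jH(\omega^j)$.

The envelopes are obtained from the $\omega^j$ by finitely many replacements of
a pair $(\omega,\omega')$ by $(\omega\vee\omega',\omega\wedge\omega')$, as in
bubble sort. By $(F_1)$, no replacement decreases the product.
\end{proof}

\begin{remark}
Lemma~\ref{lem:sort} is an entropy form of the four functions theorem \cite{AD}
and of its extension to $2K$ functions \cite{RS,AK}. For $K=2$, this use of the
sequential (Knothe--Rosenblatt) coupling comes from Gozlan, Roberto, Samson and
Tetali \cite{GRST}.
\end{remark}

\subsection{Cost of Partial Independence}

If all the $\nu_j$ are equal, the grand coupling makes the configurations
equal. We want their local averages to be nearly independent instead. It is
enough to draw a few edges of each configuration independently before coupling
the rest.

\begin{proposition}\label{prop:couple}
Let $0<D\le1$, let $\nu$ be $D$-cheap and put $\varrho=D/d$. There are random
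pairs $(S_j,\omega^j)$, $1\le j\le K$, such that:
\begin{itemize}
\item[(a)] $\omega^j$ has law $\nu$, and $S_j\subset E$ contains each edge with
probability $\varrho$, independently of the other edges and of $\omega^j$;
\item[(b)] the $K$ records $(S_j,\omega^j|_{S_j})$ are independent;
\item[(c)] the law of each envelope $\omega^{(k)}$ is $2KD$-cheap.
\end{itemize}
\end{proposition}

\begin{proof}
Draw $K$ independent records, each with the law prescribed by (a), and let $\G$
be the $\sigma$-field they generate. Given $\G$, run the grand coupling of the
$K$ laws obtained by conditioning $\nu$ on each record. Then (a) and (b) hold.
Since $S_j$ is independent of $\omega^j$,
$$H(\omega^j\mid\G)=H(\nu)-H(\omega^j|_{S_j}\mid S_j)
\ge H(\nu)-\varrho\,dN\log2\ge H(\nu)-DN.$$
Lemma~\ref{lem:sort}, applied given $\G$, yields
$$\sum_kH(\omega^{(k)})\ge\sum_kH(\omega^{(k)}\mid\G)\ge K(H(\nu)-DN)$$
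and $\sum_k\E\log\mu(\omega^{(k)})\ge K\,\E_\nu\log\mu(\omega)$. So the
relative entropies of the $K$ envelopes with respect to $\mu$ add up to at most
$K(\KL(\nu\|\mu)+DN)\le2KDN$. Each is nonnegative, hence at most $2KDN$.

Finally, apply one independent uniform element of $\Gamma$ to all the pairs.
This preserves (a) and (b) and makes the laws of the envelopes invariant. By
convexity, it does not increase their relative entropies.
\end{proof}

\section{Almost Two-Valued Observables}\label{sec:two}

We now study local edge densities that are usually close to one of two values,
normalized to be $0$ and $1$. From now on,
$$K=2^{10},\qquad w=\frac1{40K}.$$

\begin{definition}
An {\em observable} is a family of functions
$$M_x(\omega)=c_0+\sum_ec(x,e)\,\omega_e,\qquad x\in\Z^d,$$
where the coefficients $c(x,e)\ge0$ are invariant under the simultaneous action
of $\Gamma$ on $x$ and $e$. It has {\em range} $R$ if $c(x,e)=0$ unless $e$
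lies inside $x+[-R,R]^d$. Its {\em mass} is $s(M)=\sum_ec(0,e)$ and its {\em
granularity} is $\gamma(M)=\sum_ec(0,e)^2$.
\end{definition}

All our observables have finite range, so they are defined on every large
torus. Put
$$g(m)=\min\{|m|,|m-1|\},\qquad \psi(m)=\max\{0,\min\{1,3m-1\}\},
\qquad Y_x=\psi(M_x).$$
The function $g$ is $1$-Lipschitz and $\psi$ is $3$-Lipschitz. The variable
$Y_x$ indicates the phase at $x$: it is $0$ if $M_x\le1/3$ and $1$ if
$M_x\ge2/3$.

\subsection{Computing the phases of the envelopes}

The phases of the envelopes are nearly the sorted phases of the
configurations. The error is exactly zero when all the values of $M_x$ are near
$0$ or $1$. This will keep the errors from piling up over infinitely many
scales.

\begin{lemma}\label{lem:phase}
Let $0<\delta\le w$ and fix a vertex $x$. Put $g_j=g(M_x(\omega^j))$, and let
$Y_x^{[k]}$ be the $k$-th largest of the numbers $Y_x(\omega^j)$. If
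$M_x(\omega^{(k)})\in[-3\delta,1+3\delta]$ for all $k$, then for all $k$,
$$\left|Y_x(\omega^{(k)})-Y_x^{[k]}\right|\le
6\sum_i\one\{g_i>4w\}\Big(3K\delta+\sum_{j\ne i}(g_j\wedge1)\Big).$$
\end{lemma}

\begin{proof}
Write $m_j=M_x(\omega^j)$ and $m^{(k)}=M_x(\omega^{(k)})$. For any set $I$ of
$l$ indices,
\begin{equation}\label{eq:major}
\sum_{k>K-l}m^{(k)}\le\sum_{j\in I}m_j\le\sum_{k\le l}m^{(k)},
\end{equation}
because the same inequalities hold edge by edge and $c(x,e)\ge0$.

Choose $i$ with $g_i$ maximal, and put $G=\sum_{j\ne i}g_j$ and
$\eta=G+3K\delta$. Round each $m_j$, $j\ne i$, to a nearest point of $\{0,1\}$,
and let $n$ be the number of ones. Apply \eqref{eq:major} to the indices
rounded to $1$ and to those rounded to $0$, with and without $i$:
$$\sum_{k\le n}m^{(k)}\ge n-G,\qquad \sum_{k\le n+1}m^{(k)}\ge n+m_i-G,$$
$$\sum_{k\ge n+2}m^{(k)}\le G,\qquad \sum_{k\ge n+1}m^{(k)}\le m_i+G.$$
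Every $m^{(k)}$ lies in $[-3\delta,1+3\delta]$. Therefore
\begin{equation}\label{eq:three}
m^{(k)}\ge1-\eta\ \ (k\le n),\qquad |m^{(n+1)}-m_i|\le\eta,\qquad
m^{(k)}\le\eta\ \ (k\ge n+2).
\end{equation}
Let $y=(1,\dots,1,\psi(m_i),0,\dots,0)$, with $n$ ones. By \eqref{eq:three},
$|\psi(m^{(k)})-y_k|\le3\eta$. Order statistics are $1$-Lipschitz for the
supremum norm, so $|Y_x^{[k]}-y_k|\le3G$. There are two cases.
\begin{itemize}
\item If $g_i>4w$, the error is at most $\min\{1,6\eta\}$, which gives the
claim.
\item If $g_i\le4w$, then $\eta+g_i\le7Kw+4w<1/3$. By \eqref{eq:three}, both
$\psi(m^{(k)})$ and $Y_x^{[k]}$ are equal to $y_k$.\qedhere
\end{itemize}
\end{proof}

\subsection{An expansive property of envelopes}

The majority of $K$ independent bits reacts to rare changes about $\sqrt K$
times as often as a single bit does. The next result transfers this classical
fact to cheap laws.

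\begin{proposition}\label{prop:amp}
There is an absolute constant $C_1\ge1$ with the following property. Let $M$ be
an observable, $0<D\le1$ and $0<\delta\le w$, and assume that
$\zeta\bydef\sqrt{d\gamma(M)/D}\le w$. Assume that under every $2KD$-cheap law,
$$\E g(M_0)\le\delta,\qquad \PP(g(M_0)>w)\le\beta,\qquad
\PP(M_0\notin[-3\delta,1+3\delta])\le\pi,$$
where $\beta,\pi\in[0,1]$. Let $\nu$ be $D$-cheap, and let $z$ be a vertex such
that $r\bydef\E_\nu|Y_0-Y_z|\le w$. Then some $2KD$-cheap law $\nu'$ satisfies
$$\E_{\nu'}|Y_0-Y_z|\ge4r-C_1(\delta\beta+\zeta+\pi).$$
\end{proposition}

\begin{proof}
Use the coupling of Proposition~\ref{prop:couple}, and define the estimators
$$\widehat M^j_x=c_0+\varrho^{-1}\sum_{e\in S_j}c(x,e)\,\omega^j_e,
\qquad \widehat Y^j_x=\psi(\widehat M^j_x).$$
By (b), the $K$ fields $\widehat M^j$ are independent and identically
distributed. By (a), given $\omega^j$ the variable $\widehat M^j_x$ has mean
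$M_x(\omega^j)$ and variance at most $\gamma(M)/\varrho$. Hence
\begin{equation}\label{eq:est}
\E|\widehat M^j_x-M_x(\omega^j)|\le\zeta .
\end{equation}
In particular $\hat r\bydef\E|\widehat Y^j_0-\widehat Y^j_z|$ satisfies
$|\hat r-r|\le6\zeta$. Let $\widehat Y^{[k]}_x$ be the $k$-th largest of the
$\widehat Y^j_x$.

We first prove the expansion for the estimators. Call $j$ {\em clean} if
$\widehat Y^j_0=\widehat Y^j_z\in\{0,1\}$. Since
$\widehat Y^j_x\notin\{0,1\}$ implies $g(\widehat M^j_x)>1/3$,
$$\PP(j\text{ is not clean})\le6(\delta+\zeta)+\hat r\le19w\le\frac1{2K}.$$
Fix $i$. With probability at least $1/2$, all $j\ne i$ are clean. Given this,
the number of them with value $1$ is binomial with variance at most $K/4$. By
Chebyshev's inequality, it is within $\sqrt K$ of its mean with probability at
least $3/4$. So it takes some value $k-1$ with probability at least
$1/(4\sqrt K)$, where $k$ does not depend on $i$.

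Let $\mathcal B_i$ be the event that all $j\ne i$ are clean and exactly $k-1$
of them have value $1$. It has probability at least $1/(8\sqrt K)$ and is
independent of $\widehat Y^i$. On $\mathcal B_i$ we have
$\widehat Y^{[k]}_0=\widehat Y^i_0$ and $\widehat Y^{[k]}_z=\widehat Y^i_z$.
The events $\mathcal B_i\cap\{\widehat Y^i_0\ne\widehat Y^i_z\}$ are disjoint,
since $i$ is then the only index that is not clean. Thus
\begin{equation}\label{eq:four}
\E|\widehat Y^{[k]}_0-\widehat Y^{[k]}_z|\ge\frac{K\hat r}{8\sqrt K}
=4\hat r\ge4r-24\zeta .
\end{equation}

We now compare $\widehat Y^{[k]}_x$ with $Y_x(\omega^{(k)})$, for
$x\in\{0,z\}$. By \eqref{eq:est},
$\E|\widehat Y^{[k]}_x-Y^{[k]}_x|\le3K\zeta$. By (c), the hypothesis of
Lemma~\ref{lem:phase} fails with probability at most $K\pi$, and in that case
we bound the error by $1$. Put $\hat g_j=g(\widehat M^j_x)$. For $i\ne j$,
\eqref{eq:est} and independence give
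\begin{align*}
\E\left[\one\{g_i>4w\}(g_j\wedge1)\right]
&\le\frac{\zeta}{2w}+\zeta+\PP(\hat g_i>2w)\,\E\hat g_j\\
&\le\frac{\zeta}{2w}+\zeta+\Big(\beta+\frac\zeta w\Big)(\delta+\zeta).
\end{align*}
This is $\delta\beta+O(\zeta)$, and also $\PP(g_i>4w)\le\beta$. So
Lemma~\ref{lem:phase} gives
$$\E|Y_x(\omega^{(k)})-\widehat Y^{[k]}_x|=O(\delta\beta+\zeta+\pi),$$
with an absolute constant. In view of \eqref{eq:four}, we can take for $\nu'$
the law of $\omega^{(k)}$.
\end{proof}

\section{Change of Scale}\label{sec:scale}

\subsection{Box averages}

Let $\Lambda=[-\ell,\ell]^d\cap\Z^d$. Averaging an observable $M$ over boxes
gives a new observable of the same mass,
$$\overline M_x=\frac1{|\Lambda|}\sum_{y\in\Lambda}M_{x+y}.$$
We also put
$$\overline g=\frac1{|\Lambda|}\sum_{x\in\Lambda}g(M_x),\qquad
\mathrm{osc}=\frac1{|\Lambda|^2}\sum_{x,y\in\Lambda}|Y_x-Y_y|.$$

\begin{lemma}\label{lem:avg}
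We have $g(\overline M_0)\le\overline g+2\,\mathrm{osc}$ and
$\overline M_0\in[-\overline g,1+\overline g]$.
\end{lemma}

\begin{proof}
Let $n_x=\one\{M_x>1/2\}$. If $n_x=n_y$, then $|M_x-n_y|=g(M_x)$. Otherwise
$Y_x$ and $Y_y$ lie on opposite sides of $1/2$, and
$$|M_x-n_y|-g(M_x)=\min\{1,|2M_x-1|\}\le2|Y_x-\tfrac12|\le2|Y_x-Y_y|.$$
Now $g(\overline M_0)\le|\overline M_0-n_y|\le|\Lambda|^{-1}\sum_x|M_x-n_y|$
for each $y$. Averaging over $y$ gives the first claim. The second follows from
$-g(m)\le m\le1+g(m)$.
\end{proof}

The next lemma turns a bound in expectation for all cheap laws into a bound
that holds with high probability in a large box.

\begin{lemma}\label{lem:ld}
Let $M$ have range $R$, let $\delta,D>0$, and assume that
$\E g(M_0)\le\delta$ under every $D$-cheap law. Let $\ell\ge4dR$,
$\ell\ge8d(\log q)/D$ and $L\ge4d(2\ell+2R+1)$. Then every $D'$-cheap law $\nu$
satisfies
$$\nu(\overline g>3\delta)\le\frac{4D'}{D}+\frac{2}{D|\Lambda|}.$$
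\end{lemma}

\begin{proof}
Put $V=|\Lambda|$. The event $\A=\{\overline g>3\delta\}$ depends on the edges
inside a box $B$ of side $b=2\ell+2R+1$. Pack $I=\lfloor L/b\rfloor^d$ disjoint
translates of $B$ in $T$, and let $\A_1,\dots,\A_I$ be the corresponding
translates of $\A$. The assumptions give $V/|B|\ge1-dR/\ell\ge3/4$ and
$I|B|/N\ge1-db/L\ge3/4$. Hence $N/2\le IV\le N$.

Let $\mathcal H$ be the $\Gamma$-invariant event
$\{N^{-1}\sum_{x\in T}g(M_x)>\delta\}$. We have $\mu(\mathcal H)<e^{-DN}$.
Otherwise $\mu(\cdot\mid\mathcal H)$ would be a $D$-cheap law with
$\E g(M_0)>\delta$.

Let $\pi^-$ and $\pi^+$ be the minimum and maximum of $\mu(\A\mid\xi)$ over the
states $\xi$ of the edges not inside $B$. If all the $\A_i$ occur, so does
$\mathcal H$. Thus $(\pi^-)^I\le e^{-DN}$, and $\pi^-\le e^{-DV}$. Since
$|\partial B|\le2d|B|/b\le2dV/\ell$, fact $(F_2)$ gives
$$\pi^+\le q^{4dV/\ell}e^{-DV}\le e^{-DV/2}.$$
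Conditioning on one box after another, we get
$\E_\mu\exp\big(\frac{DV}2\sum_i\one_{\A_i}\big)\le2^I$. By \eqref{eq:ent} and
the invariance of $\nu$,
$$\tfrac12DVI\,\nu(\A)\le D'N+I\log2\le2D'IV+I.\qedhere$$
\end{proof}

\subsection{A criterion for a gap in the density}

\begin{theorem}\label{thm:crit}
There are absolute constants $\eps_1>0$ and $C_3$ with the following property.
Let $d\ge8\log q$ and $1/d\le\eps\le\eps_1$. Let $M$ be an observable of range
$d$, with $s(M)\le d^2$ and $\gamma(M)\le d^{-63}$. Assume that, for all large
$L$, every $d^{-1}$-cheap law satisfies
\begin{equation}\label{eq:hyp}
\E g(M_0)\le\eps\qquad\text{and}\qquad\E|M_0-M_{e_1}|\le\eps,
\end{equation}
where $e_1$ is a unit vector. If $p$ is regular, then
$g(\E_\phi M_0)\le C_3\eps$.
\end{theorem}

\begin{proof}
Fix the constants
$$\delta=\frac{w}{16C_1},\qquad C_2=\frac{16C_1}{\delta},\qquad C_3=5C_2,
\qquad\eps_1=\frac\delta{C_3}.$$
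Note that $d\ge1/\eps_1\ge1/w=40960$.

\paragraph{The scales.}
For $n\ge0$, let
$$D_n=d^{-60^n},\qquad\ell_{n+1}=D_n^{-3},\qquad
\Lambda_{n+1}=[-\ell_{n+1},\ell_{n+1}]^d\cap\Z^d.$$
Let $M^0=M$, and let $M^{n+1}$ be the average of $M^n$ over boxes
$\Lambda_{n+1}$. Put $Y^n_x=\psi(M^n_x)$. We record three properties.
\begin{itemize}
\item For $n\ge1$, $M^n$ has range $2\ell_n$, and $\ell_{n+1}=\ell_n^{60}$. So
for every $n\ge0$ and large $L$, the size conditions of Lemma~\ref{lem:ld} hold
for $M^n$ with $\ell=\ell_{n+1}$ and $D=D_n$.
\item We have $\gamma(M^n)\le D_n^{63}$. For $n=0$ this is an assumption. For
any observable, invariance gives $\sum_xc(x,e)=s/d$, where $s$ is its mass.
Hence for $n\ge1$ each coefficient of $M^n$ is at most $s(M)/(d|\Lambda_n|)$,
and
$$\gamma(M^n)\le\frac{s(M)^2}{d|\Lambda_n|}\le d^3D_n^{d/20}\le D_n^{63}.$$
\item By convexity, the second bound in \eqref{eq:hyp} holds for each $M^n$.
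\end{itemize}

Let $\alpha_n,\beta_n,\pi_n$ be the suprema over $D_n$-cheap laws of
$$\E g(M^n_0),\qquad\PP(g(M^n_0)>w),\qquad
\PP(M^n_0\notin[-3\delta,1+3\delta]),$$
and put $\eta_n=C_1(\delta\beta_n+D_n+\pi_n)$. We show by induction that, for
each $n$ and all large enough $L$,
\begin{equation}\label{eq:ind}
\alpha_n\le\eps+4C_2\eps(1-2^{-n}),\qquad D_n+\eta_n\le C_2\eps\,2^{-n}.
\end{equation}
For $n=0$, Markov's inequality gives $\beta_0\le\eps/w$ and
$\pi_0\le\eps/(3\delta)$, and \eqref{eq:ind} follows. Assume \eqref{eq:ind} for
some $n$. Then $\alpha_n\le\delta$ and $\eta_n\le w$.

\paragraph{The phase varies slowly.}
Let $\rho_j$ be the supremum of $\E|Y^n_0-Y^n_z|$ over all $z$ with
$\|z\|_1\le2^j$ and all $D_n(2K)^{-j}$-cheap laws. Then $\rho_0\le3\eps\le w$.
Let $j_*$ be the least integer with $2^{j_*}\ge2d\ell_{n+1}$. Since
$2^{j_*}\le D_n^{-5}$ and $2K=2^{11}$,
$$D_n(2K)^{-j_*}\ge D_n^{56}\ge D_{n+1}.$$

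Suppose that $j<j_*$ and $\rho_j\le w$, and put $D=D_n(2K)^{-j-1}$. Then
Proposition~\ref{prop:amp} applies to $M^n$, with
$\zeta\le(dD_n^{63}/D_{n+1})^{1/2}\le D_n$. So for every $D$-cheap law and
every $\|z\|_1\le2^j$,
$$4\,\E|Y^n_0-Y^n_z|\le\rho_j+\eta_n.$$
A vector of norm at most $2^{j+1}$ is a sum of two such vectors. By the
triangle inequality and invariance, $\rho_{j+1}\le(\rho_j+\eta_n)/2\le w$.
Iterating, we obtain
\begin{equation}\label{eq:rn}
r_n\bydef\rho_{j_*}\le2^{-j_*}+\eta_n\le D_n+\eta_n\le C_2\eps\,2^{-n}.
\end{equation}

\paragraph{The next scale.}
Consider a $D_{n+1}$-cheap law, and define $\overline g$ and $\mathrm{osc}$
from $M^n$ and $\Lambda_{n+1}$. Two points of $\Lambda_{n+1}$ are at distance
at most $2^{j_*}$, so $\E\,\mathrm{osc}\le r_n$. Also
$\E\overline g\le\alpha_n$, and Lemma~\ref{lem:ld} gives
$$\PP(\overline g>3\delta)\le4D_n^{59}+\frac{2}{D_n|\Lambda_{n+1}|}\le D_n.$$
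As $3\delta\le w/2$, Lemma~\ref{lem:avg} and Markov's inequality give
$$\alpha_{n+1}\le\alpha_n+2r_n,\qquad\pi_{n+1}\le D_n,\qquad
\beta_{n+1}\le D_n+\frac{4r_n}{w}.$$
With \eqref{eq:rn}, the first bound of \eqref{eq:ind} follows for $n+1$. For
the second, use the value of $\delta$ and $D_n\le\eps2^{-n}$:
$$D_{n+1}+\eta_{n+1}\le\frac{r_n}4+(3C_1+1)D_n\le C_2\eps\,2^{-n-1}.$$
This completes the induction.

\paragraph{Infinite volume.}
Apply \eqref{eq:ind} to $\mu$ and let $L\to\infty$. We get
$\E_\phi g(M^n_0)\le C_3\eps$ for all $n$. The variable $M^n_0$ is a convex
combination of translates of $|\Lambda_n|^{-1}\sum_{x\in\Lambda_n}M_x$. By the
ergodic theorem, it tends to $\E_\phi M_0$ in $L^1(\phi)$. Since $g$ is
Lipschitz, $g(\E_\phi M_0)\le C_3\eps$.
\end{proof}

\begin{remark}
The dimension enters through the bound on $\gamma(M^n)$. Shrinking distances by
a factor $\ell$ with envelopes multiplies the cost by a fixed power of $\ell$.
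Making the averages over boxes of side $\ell$ independent costs only about
$\ell^{-d}$ per site.
\end{remark}

\section{Application to High Dimensions}\label{sec:appl}

\subsection{The mean-field estimate}

Let $P$ be the transition operator of simple random walk, let $\deg(x)$ be the
number of open edges at $x$, and let $t=65$. We use the observable
\begin{equation}\label{eq:M}
M_x=\frac{(P^t\deg)(x)-a_0}{a_1-a_0}.
\end{equation}
It has range $t+1$ and mass $2d/(a_1-a_0)$. For an edge $e=\{y,y'\}$, its
coefficient is $(P^t(x,y)+P^t(x,y'))/(a_1-a_0)$. The steps of a closed walk in
$\Z^d$ can be grouped into opposite pairs, so there are at most $(2t)^t(2d)^t$
closed walks of length $2t$ from the origin. Therefore
$$\gamma(M)\le\frac{4d\,P^{2t}(0,0)}{(a_1-a_0)^2}
\le\frac{4d\,(t/d)^t}{(a_1-a_0)^2}.$$
For large $d$, the range, mass and granularity of $M$ thus meet the
requirements of Theorem~\ref{thm:crit}.

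For $m,m'\in[0,1]$, define
$$J(m,m')=mm'+\frac{(1-m)(1-m')}{q-1},$$
$$\Phi_\lambda(m)=h(m)+(1-m)\log(q-1)+\frac\lambda2J(m,m).$$
In the variable $x=m-1/2$, the linear terms of $\Phi_{\lambda_c}$ cancel, and
its derivative is
$$\frac{2q\log(q-1)}{q-2}\,x-\log\frac{1+2x}{1-2x}.$$
This function is odd, is strictly concave on $(0,1/2)$, and vanishes at $x=0$
and at $x=1/2-1/q$. So $\Phi_{\lambda_c}$ has exactly two maximizers, $1/q$ and
$1-1/q$. Call its maximum $\Phi_*$. Direct substitution shows that
$\lambda_cJ(m,m)$ equals $a_0$ at $m=1/q$ and $a_1$ at $m=1-1/q$.

\begin{proposition}\label{prop:mf}
For bounded $\lambda$, all $L\ge d$ and all $m\in[0,1]$,
\begin{equation}\label{eq:low}
N^{-1}\log Z\ge\Phi_\lambda(m)-O(1/d).
\end{equation}
Moreover, consider any sequence with $d\to\infty$, $\lambda\to\lambda_c$ and
$L\ge d$, and any sequence of $d^{-1}$-cheap laws $\nu$. Then
$$N^{-1}\log Z\to\Phi_*,\qquad\E_\nu g(M_0)\to0,\qquad
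\E_\nu|M_0-M_{e_1}|\to0.$$
\end{proposition}

The proof is given in Appendix~\ref{app:mf}.

\subsection{The jump of the edge density}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i) and of $\phi^0\ne\phi^1$]
We regard $f$ and $\Delta^i$ as functions of $\lambda$. By
Proposition~\ref{prop:mf}, $f(\lambda_c)\to\Phi_*$. For a fixed small $\tau>0$,
\eqref{eq:low} at the two maximizers gives
$$f(\lambda_c-\tau)\ge\Phi_*-\frac{\tau a_0}{2\lambda_c}-o(1),\qquad
f(\lambda_c+\tau)\ge\Phi_*+\frac{\tau a_1}{2\lambda_c}-o(1).$$
We have $\log\frac{\lambda_c}{\lambda_c-\tau}\ge\frac\tau{\lambda_c}
\ge\log\frac{\lambda_c+\tau}{\lambda_c}$. So the convexity in $(F_4)$ yields
$$\Delta^1(\lambda_c-\tau)\le a_0+o(1),\qquad
\Delta^0(\lambda_c+\tau)\ge a_1-o(1).$$
Define $\lambda_t=\sup\{\lambda:\Delta^0(\lambda)\le(a_0+a_1)/2\}$, and let
$p_t$ be the corresponding value of $p$. The last display shows that
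$\lambda_t\to\lambda_c$. Hence $2dp_t\to\lambda_c$.

Let $0<\eps\le\eps_1$ with $C_3\eps<1/2$. By Proposition~\ref{prop:mf}, there
is $\tau>0$ such that \eqref{eq:hyp} holds for all large $d$, all
$|\lambda-\lambda_c|\le\tau$ and all $L\ge d$. For each regular $\lambda$ in
this interval, Theorem~\ref{thm:crit} gives
$$g\left(\frac{\Delta(\lambda)-a_0}{a_1-a_0}\right)\le C_3\eps.$$
The ratio is at most $1/2$ for $\lambda<\lambda_t$ and more than $1/2$ for
$\lambda>\lambda_t$. So it is within $C_3\eps$ of $0$ on the left of
$\lambda_t$, and within $C_3\eps$ of $1$ on the right.

As one-sided derivatives of a convex function, $\Delta^0$ is left-continuous
and $\Delta^1$ is right-continuous. Letting $\lambda$ tend to $\lambda_t$
through regular values, we obtain
$$|\Delta^i(\lambda_t)-a_i|\le C_3\eps(a_1-a_0),\qquad i=0,1.$$
In particular $\Delta^0(\lambda_t)<\Delta^1(\lambda_t)$ for all large $d$. Since
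$\eps$ is arbitrary, (i) follows.
\end{proof}

\subsection{The jump of the percolation probability}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
Take $p=p_t$ and an edge $e=\{x,y\}$. Given the other edges, $e$ is open with
probability $p$ if they connect $x$ to $y$, and with probability
$p/(p+q(1-p))$ otherwise. This gives the usual identity
$$\phi^i(\omega_e=1)=\frac pq\left(1+(q-1)\phi^i(x\leftrightarrow y)\right).$$
By (i), $\phi^0(x\leftrightarrow y)\to0$ and
$\phi^1(x\leftrightarrow y)\to\theta_*^2$. Positive association and the
uniqueness of the infinite cluster give
$(\theta^0)^2\le\phi^0(x\leftrightarrow y)$. So $\theta^0\to0$.

Let $C$ be a finite set of vertices containing $x$ and $y$. The probability
that the cluster of $x$ equals $C$ is a product of two factors. The first is
the probability that all edges leaving $C$ are closed, which is no larger under
$\phi^1$ than under $\phi^0$. The second is the probability that $C$ is
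connected under the free measure on $C$, which is the same in both cases.
Summing over $C$ gives
$\phi^1(x\leftrightarrow y)\le\theta^1+\phi^0(x\leftrightarrow y)$. Hence
$\liminf\theta^1\ge\theta_*^2$.
\end{proof}

\subsection{The percolation threshold}

We use the following inequality of Duminil-Copin, Raoufi and Tassion
\cite[Theorem 1.1]{DRT}. Consider finitely many bits $b_i$ whose law is
strictly positive and satisfies the lattice condition of $(F_1)$. Let $F$ be an
increasing $\{0,1\}$-valued function computed by a decision tree. Then
\begin{equation}\label{eq:osss}
\mathrm{Var}(F)\le\sum_i\PP(\text{the tree queries }b_i)\,\mathrm{Cov}(F,b_i).
\end{equation}
We apply it with a ghost field, following Hutchcroft \cite{Hu}, and integrate
as Aizenman and Barsky do \cite{AB}.

\begin{proof}[Proof of Theorem~\ref{thm:main}(iii)]
By (ii), $p_c\le p_t$ for large $d$. Put $u=\log v$, and let $u_c\le u_t$
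correspond to $p_c$ and $p_t$. By (i), it is enough to show that
$u_t-u_c\to0$.

Mark each vertex of $T$ independently with probability $1-e^{-y}$. Let $F$
indicate that the cluster of $0$ contains a mark, and put $m(u,y)=\E F$. This
function increases in both variables. To compute $F$, query all the marks and
then explore the clusters of the marked vertices. Each edge is queried with
probability at most $2m$. The covariances of $F$ with the edges add up to
$\partial_um$. Those with the marks add up to
$(1-e^{-y})\partial_ym\le y\,\partial_ym$. Dividing \eqref{eq:osss} by $m$, we
get
$$1-m\le2\,\partial_um+y\,\partial_y\log m.$$
Take regular values $u_c<u_1<u_2<u_t$ and $0<y_1<y_2$. Integrate against
$du\,dy/y$ on $[u_1,u_2]\times[y_1,y_2]$, and divide by $\log(y_2/y_1)$:
$$(u_2-u_1)\big(1-m(u_2,y_2)\big)\le2m(u_2,y_2)
+(u_2-u_1)\frac{\log(1/m(u_1,y_1))}{\log(y_2/y_1)}.$$
As $L\to\infty$, $m(u_i,y)$ tends to $\E_\phi[1-e^{-y|C_0|}]$, where $C_0$ is
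the cluster of the origin. This limit decreases to $\theta(u_i)>0$ as
$y\downarrow0$. Letting $y_1\to0$ and then $y_2\to0$ gives
$(u_2-u_1)(1-\theta(u_2))\le2\theta(u_2)$. Since
$\theta(u_2)\le\theta^0(p_t)$, we conclude that
$$u_t-u_c\le\frac{2\theta^0(p_t)}{1-\theta^0(p_t)}\longrightarrow0.\qedhere$$
\end{proof}

\section{Conclusion}

The proof of the jump has two parts. Mean-field theory shows that the edge
density is almost two-valued on one scale, for every law close to equilibrium.
Envelopes carry this property to all larger scales. The second part uses only
the lattice condition, the bound on boundary effects and the symmetries of
$\Z^d$. This is why the integrality of $q$ plays no role.

The full conjecture on $Q(d)$ remains open. Our dimension $d_0(q)$ is very
large and depends on $q$, whereas $d\ge6$ should be enough for all $q>2$. It
also remains to exclude a sparse infinite cluster in a short interval below
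$p_t$ (Remark~\ref{rem:pc}).

\appendix

\section{Proof of Proposition \ref{prop:mf}}\label{app:mf}

We compare the model with the two-spin model of \cite{BBC}, then analyze the
spins, and finally return to the edges. Limits are taken along the sequence in
the statement.

\paragraph{A two-spin model.}
For $\omega\in\{0,1\}^E$ and $\sigma\in\{0,1\}^T$, put
$$W(\omega,\sigma)=\prod_{x\in T}(q-1)^{1-\sigma_x}
\prod_{\{x,y\}\text{ open}}vJ(\sigma_x,\sigma_y).$$
Let $Z'$ be the total mass of $W$, and let $\mu'=W/Z'$. The weight vanishes
unless $\sigma$ is constant on each cluster. Summing over $\sigma$ gives
$$W(\omega)\bydef\sum_\sigma W(\omega,\sigma)
=v^{|\omega|}\prod_C\left(1+(q-1)^{n(C)-e(C)}\right),$$
where the cluster $C$ has $n(C)$ vertices and $e(C)$ open edges. The factor of
$C$ equals $q$ if $C$ is a tree, and lies in $[1,q]$ otherwise. If
$\cyc(\omega)$ is the number of clusters that contain a cycle, then
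\begin{equation}\label{eq:comp}
W(\omega)\le v^{|\omega|}q^{\kappa(\omega)}\le q^{\cyc(\omega)}W(\omega).
\end{equation}
In particular $Z'\le Z$. Summing over $\omega$ instead shows that $\sigma$ has
weight
\begin{equation}\label{eq:spin}
\prod_x(q-1)^{1-\sigma_x}\prod_{\{x,y\}\in E}\big(1+vJ(\sigma_x,\sigma_y)\big).
\end{equation}
Given $\sigma$, the edges are independent under $\mu'$, each open with
probability $vJ/(1+vJ)\le v$.

We have $|\log(1+vJ)-vJ|\le v^2$ and $dv=\lambda/2$. Apply the Gibbs
variational principle to \eqref{eq:spin}, with independent spins of mean $m$.
This gives $N^{-1}\log Z'\ge\Phi_\lambda(m)-O(1/d)$, and proves \eqref{eq:low}.

\paragraph{Few clusters contain a cycle.}
Fix an integer $l$, and let $X$ be the largest number of vertex-disjoint open
cycles of length at most $l$. Then $\cyc\le N/l+X$. Expanding
$e^X=(1+(e-1))^X$, we bound $e^X$ by the sum of $2^{|\mathcal F|}$ over all
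families $\mathcal F$ of such disjoint open cycles. The torus has at most
$N(2d)^{j-1}$ cycles of length $j$. So $(F_1)$ gives
$$\log\E_\mu e^X\le2N\sum_{j\le l}(2d)^{j-1}p^j=O_l(N/d).$$
By \eqref{eq:ent}, $\E_\nu X=O_l(N/d)$. As $l$ is arbitrary,
$\E_\nu\cyc=o(N)$.

Extend $\nu$ to the invariant law
$\nu'(\omega,\sigma)=\nu(\omega)\mu'(\sigma\mid\omega)$. By \eqref{eq:comp},
\begin{equation}\label{eq:close}
\KL(\nu'\|\mu')+\log(Z/Z')\le\KL(\nu\|\mu)+(\log q)\,\E_\nu\cyc=o(N).
\end{equation}
Both terms on the left are nonnegative, so both are $o(N)$. From now on, $\E$
and $H$ refer to $\nu'$.

\paragraph{The spins.}
By \eqref{eq:close}, the law of $\sigma$ has relative entropy $o(N)$ with
respect to the normalized weight \eqref{eq:spin}. Since $J$ is affine in each
variable, this means that
\begin{equation}\label{eq:var}
\frac{\log Z'}N=\frac{H(\sigma)}N
+\E\left[(1-\sigma_0)\log(q-1)+\frac\lambda2J\big(\sigma_0,P\sigma(0)\big)\right]
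+o(1).
\end{equation}
We now condition on a sparse sample, a standard device in mean-field
approximation (see \cite{JKR}). Let $S$ contain each vertex independently with
probability $\varrho=d^{-1/2}$, independently of $(\omega,\sigma)$. Put
$m_x=\E[\sigma_x\mid S,\sigma|_S]$. The joint law of $(\omega,\sigma,m)$ is
$\Gamma$-invariant, and
$$H(\sigma)\le\varrho N\log2+N\,\E h(m_0).$$
The estimator $\varrho^{-1}P(\sigma\one_S)(0)$ of $P\sigma(0)$ has mean square
error at most $1/(2d\varrho)$. The conditional expectation $Pm(0)$ does at
least as well, so
\begin{equation}\label{eq:Pm}
\E\big(P\sigma(0)-Pm(0)\big)^2\to0.
\end{equation}
Consequently
$$\E J(\sigma_0,P\sigma(0))=\E J(\sigma_0,Pm(0))+o(1)=\E J(m_0,m_{e_1})+o(1).$$
Insert these bounds in \eqref{eq:var}, together with the identity
$$J(m,m')=\tfrac12J(m,m)+\tfrac12J(m',m')-\frac{q}{2(q-1)}(m-m')^2.$$
With the lower bound on $Z'$, we obtain
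$$\Phi_*-o(1)\le\frac{\log Z'}N\le\E\,\Phi_{\lambda_c}(m_0)
-\frac{\lambda_cq}{4(q-1)}\,\E(m_0-m_{e_1})^2+o(1).$$
Since $\Phi_{\lambda_c}\le\Phi_*$, this and \eqref{eq:close} show that
$N^{-1}\log Z\to\Phi_*$. By continuity of $\Phi_{\lambda_c}$ on $[0,1]$, it
also follows that
\begin{equation}\label{eq:m}
\E|m_0-m_{e_1}|\to0,\qquad
\E\,\mathrm{dist}\big(m_0,\{1/q,1-1/q\}\big)\to0.
\end{equation}

\paragraph{The edges.}
Let
$$b(y)\bydef\E_{\mu'}[\deg(y)\mid\sigma]
=\lambda J(\sigma_y,P\sigma(y))+O(1/d),\qquad
X'\bydef\sum_x\left|P^t(\deg-b)(x)\right|.$$
Under $\mu'$ and given $\sigma$, the variance of $(P^t\deg)(x)$ is at most
$4dv\sum_yP^t(x,y)^2\le\lambda/d$. Hence
$\E_{\mu'}[X'\mid\sigma]\le N\sqrt{\lambda/d}$.

Changing one edge changes $X'$ by at most $2$. Revealing the $dN$ edges one at
a time therefore gives a martingale whose increments are bounded by $2$ and
have conditional variance at most $4v$. Since $e^z\le1+z+z^2$ for $|z|\le1$,
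we get for $0<s\le1/2$
$$\log\E_{\mu'}e^{sX'}\le sN\sqrt{\lambda/d}+2s^2\lambda N.$$
By \eqref{eq:ent} and \eqref{eq:close}, $\limsup\E X'/N\le2s\lambda_c$. As $s$
is arbitrary, invariance gives $\E|P^t(\deg-b)(0)|\to0$.

By \eqref{eq:Pm} and \eqref{eq:m}, $\E|P\sigma(y)-m_0|\to0$ uniformly over the
vertices $y$ at distance at most $t$ from $0$. Averaging over $y$ with weights
$P^{t-1}(0,y)$ gives $\E|P^t\sigma(0)-m_0|\to0$. Up to errors that tend to $0$
in $L^1$, we can therefore write
$$(P^t\deg)(0)\approx\lambda\sum_yP^t(0,y)J(\sigma_y,m_0)
=\lambda J\big(P^t\sigma(0),m_0\big)\approx\lambda_cJ(m_0,m_0).$$
By invariance, the same holds at $e_1$. The Lipschitz function
$m\mapsto\lambda_cJ(m,m)$ sends $1/q$ to $a_0$ and $1-1/q$ to $a_1$. So
\eqref{eq:m} and the definition \eqref{eq:M} give $\E g(M_0)\to0$ and
$\E|M_0-M_{e_1}|\to0$. \qed

\end{document}
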